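\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pet}{Pet}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
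\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cyc}{\mathrm{cy}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\kk}{\langle\kappa\rangle}

\title{The non-commutative main conjecture for the adjoint of a modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a modular form which is ordinary, with big Galois image, at a prime $p\ge5$. We prove the cyclotomic Iwasawa main conjecture, as an exact equality, for the adjoint of $f$ twisted by any Artin representation whose image is a $p$-group. We then prove the non-commutative main conjecture for the adjoint over $K\QQ^{\cyc}$, for every Galois $p$-extension $K/\QQ$ in which each ramified prime $\ell\ne p$ is $1$ modulo $p$ times its ramification index. Every finite $p$-group is the Galois group of such a field.
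\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}

Let $f$ be a newform which is ordinary at $p$. Greenberg's main conjecture predicts that the symmetric square $p$-adic $L$-function of $f$ generates the characteristic ideal of the adjoint Selmer group over the cyclotomic $\Zp$-extension $\QQ^{\cyc}$. Using Asai--Flach classes, Loeffler and Zerbes \cite{LZ} showed, under a big image hypothesis, that the characteristic ideal divides $p^t$ times the $p$-adic $L$-function for some $t$.

Greenberg's conjecture is the first case of the non-commutative main conjecture of \cite{CFKSV,FK}. Given a Galois extension $K_\infty/\QQ$ containing $\QQ^{\cyc}$, this asks for one element of a $K_1$-group which interpolates the $L$-values of all Artin twists, and whose boundary is the class of the Selmer group over $K_\infty$. It implies a main conjecture for each twist, and also congruences between different twists.

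\subsection{Overview of the results}

We treat $K_\infty=K\QQ^{\cyc}$, where $K/\QQ$ is a finite Galois $p$-extension. Theorem \ref{thm:A} is the main conjecture for each Artin twist, for arbitrary $K$. For $K=\QQ$ and $p\ge5$ it replaces the divisibility of \cite{LZ} by an equality. Theorem \ref{thm:B} is the non-commutative conjecture, including the existence of the $p$-adic $L$-function, under a congruence condition on the tamely ramified primes. We assume nothing about $\mu$-invariants.

Most of the paper proves an abelian equivariant main conjecture over each subfield $F$. We construct no Euler system. The starting point is that the $p$-adic $L$-function of the Hida family of $f$ over an extension of $F$ is integral. It follows that if the $p$-adic $L$-function over $F$ vanishes at a character $\psi$ of finite order, in some weight, then the characteristic power series vanishes in that weight at a \emph{power} of $\psi$ (\S3). We adjoin tame variables to join up the components of the characteristic divisor (\S4). A rigidity argument then identifies the two divisors up to $\psi\mapsto\psi^{-1}$, and a trivial zero decides between the two possibilities (\S5). In \S6 we remove the tame variables.

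In \S7 we deduce the non-abelian congruences from the abelian results. For this we embed $K$ in a larger $p$-extension whose Galois group approximates a free product of abelian groups. This is the only place where the condition on the ramified primes is used, and we have not been able to remove it.

\subsection{Relation to other work}

The closest earlier result is \cite{LZ}. That paper also reports on an Euler system announced by Sangiovanni and Skinner, and on an unpublished lower bound of Urban. The study of adjoint Selmer groups through the congruence modules of base changes is due to Hida \cite{Hi}, and Urban \cite{Ur} conjectured an abelian equivariant formula for these modules. The non-commutative conjecture for adjoints is discussed by Aribam \cite{Ar}. For results on the Tate motive see Ritter--Weiss \cite{RW} and Kakde \cite{Ka}, and for CM elliptic curves see \cite{BV}.

Like \cite{RW,Ka}, which follow a strategy of Burns and Kato, we use the integral logarithm of Oliver and Taylor. Our measure is a form of the doubling construction of B\"ocherer--Schmidt \cite{BS} and Liu \cite{Li}. The auxiliary primes are chosen as in Taylor--Wiles patching and in \cite{MR}, and we take limits along an ultrafilter, following Scholze and Sweeting \cite{Sw}. The use of power series with many torsion zeros is modelled on Hida's rigidity arguments, and rests on a theorem of Monsky \cite{Mo,Se}. The power of $p$ over $\QQ$ is fixed by Dasgupta's trivial zero formula \cite{Da}.

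\section{Statement of the theorems}

\subsection{Galois representations}

Fix an isomorphism $\mathbf{C}\cong\overline{\QQ}_p$. Frobenius elements $\Fr_v$ are geometric, and correspond to uniformizers. We write $\kappa=\omega\kk$ for the cyclotomic character, with $\omega$ its Teichm\"uller part.

\begin{assumption}\label{ass}
$f$ is a newform of weight $k\ge2$, level $N$ and trivial character, ordinary at a prime $p\ge5$ not dividing $N$. Its Galois representation $\rho_f$ takes values in $\GL_2(\cO)$, where $\cO$ is finite and unramified over $\Zp$, and $\rho_f(G_{\QQ^{\ab}})=\SL_2(\cO)$.
\end{assumption}

These are the hypotheses of \cite{LZ}, with $p=3$ excluded. Let $\FF_q$ be the residue field of $\cO$. We write $\cO'$ for a sufficiently large finite unramified extension of $\cO$. The notation $a\sim b$ means that $a$ and $b$ differ by a unit, and $a\approx b$ means that they differ by a unit times a non-zero constant.

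Let $T$ be the rank $3$ adjoint of $\rho_f$, and $V=T[1/p]$. At $p$ there is a filtration $\sF^2T\subset\sF^1T\subset T$ with graded characters $\nu,1,\nu^{-1}$. Here $\nu\kappa^{1-k}$ is unramified and sends $\Fr_p$ to $\alpha^2$, where $\alpha$ is the unit root of the Hecke polynomial. Put $\beta=p^{k-1}/\alpha$.

\subsection{Periods and $L$-values}

For a geometric representation $U$ we write $L(U)$ for $L(U,0)$, and a superscript indicates omitted Euler factors. Put $\gamma_v(U)=\varepsilon_v(U)L_v(U^*(1))/L_v(U)$. Over any number field we use the standard additive character of $\QQ$ composed with the trace, and self-dual measures.

Consider the classes in $H^1(G_{\QQ,Np},V/T)$ which become unramified at $p$ modulo $\sF^2$. This is Wiles' Selmer group, and it is finite. Let $\eta_f$ generate the Fitting ideal of its dual, and put
\[
\Omega_f=\frac{(k-1)!\,(1-\beta/\alpha)(1-\beta/p\alpha)\,L^N(V(1))}{\pi^k\,\eta_f}.
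\]

\begin{remark}
This is the normalisation dictated by the Bloch--Kato formula for $L(\ad f,1)$; compare \cite{DFG}. It differs from the period used in \cite{LZ} by a power of $\pi$ and a non-zero algebraic number. We do not compute the valuation of that number.
\end{remark}

Let $K/\QQ$ be a finite Galois $p$-extension; it is automatically totally real. Put $\cG=\Gal(K\QQ^{\cyc}/\QQ)$ and $\Gamma=\Gal(\QQ^{\cyc}/\QQ)$. Let $\Sigma$ be a finite set of primes containing those which divide $Np$ or ramify in $K$. For an Artin representation $\rho$ of $\cG$, put
\[
\Lambda(\rho)=\frac{L^\Sigma(V\otimes\rho\kk^{2-k})}{\gamma_p(\nu\otimes\rho\kk^{2-k})\,\Omega_f^{\dim\rho}}.
\]
The numerator is the leftmost critical value $L^\Sigma(\ad f\otimes\rho\omega^{k-2},2-k)$.

\subsection{The Selmer group}

Let $\cT=T\otimes\cO[[\cG]]$, and let $X$ be the $H^2$ of the Selmer complex
\begin{equation}\label{eq:SC}
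\operatorname{Cone}\Big(R\Gamma(G_{\QQ,\Sigma},\cT)\to R\Gamma(\QQ_p,\cT/\sF^2\cT)\oplus\bigoplus_{\ell\in\Sigma\setminus\{p\}}R\Gamma(\QQ_\ell,\cT)\Big)[-1].
\end{equation}
This is a right $\cO[[\cG]]$-module. By Poitou--Tate duality it is, up to a finite group, the Pontryagin dual of the $\Sigma$-imprimitive Greenberg Selmer group of $(V/T)(1)$ over $K\QQ^{\cyc}$, with the local condition $\sF^1$ at $p$. For $\rho:\cG\to\GL_n(\cO_\rho)$ put $X(\rho)=X\otimes_{\cO[[\cG]]}\cO_\rho[[\Gamma]]^n$, where $\cG$ acts on the second factor through $\rho$ times the tautological character.

\subsection{The main theorems}

Assumption \ref{ass} is in force throughout.

\begin{introtheorem}\label{thm:A}
Let $\rho$ be an Artin representation of $\cG$, with $\cO_\rho$ sufficiently large. Then $X(\rho)$ is a torsion $\cO_\rho[[\Gamma]]$-module. Its characteristic ideal has a generator $L_p(\rho)$ whose value at $\theta\kk^{2-k}$ is $\Lambda(\rho\theta)$, for every character $\theta$ of $\Gamma$ of finite order.
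\end{introtheorem}

\begin{introtheorem}\label{thm:B}
Suppose that each prime $\ell\ne p$ which ramifies in $K$, with ramification index $e_\ell$, satisfies $\ell\equiv1\pmod{pe_\ell}$. Then there is an exact sequence
\[
0\to\cO'[[\cG]]^a\xrightarrow{\ \bM\ }\cO'[[\cG]]^a\to X\otimes\cO'\to0
\]
such that $\det\big((\rho\kk^{2-k})(\bM)\big)=\Lambda(\rho)$ for every Artin representation $\rho$ of $\cG$.
\end{introtheorem}

Thus the class of $\bM$ in $K_1$ of the total quotient ring of $\cO'[[\cG]]$ is a non-commutative $p$-adic $L$-function, and its boundary is $[X\otimes\cO']$. By the Scholz--Reichardt construction \cite[Ch.~2]{Ser}, every finite $p$-group is the Galois group of a field $K$ as in Theorem \ref{thm:B}.

\begin{remark}
The stated values determine $L_p(\rho)$. For $k>2$ we do not discuss interpolation at the other critical integers. For $\rho=1$, the function $L_p(\rho)$ is Schmidt's \cite{Sc}, with period $\Omega_f$ and without the Euler factors in $\Sigma\setminus\{p\}$. Restoring these factors (Lemma \ref{lem:prim}) and applying the functional equation gives the conjecture stated in \cite{LZ}, for this period.
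\end{remark}

\section{Selmer complexes and $p$-adic $L$-functions over totally real fields}

\subsection{The Hida family and the base fields}

Let $\II$ be the normalised branch of the Hida family through $f$. It is a local domain with residue field $\FF_q$, finite and free over the weight algebra $\cO[[W]]$. It is \'etale at the $\cO$-point $f$, which we place over $W=0$. We twist its Galois representation $\rho_\II$ so that $\det\rho_\II=\det\rho_f$. Write $T_\II,\nu_\II$ for the analogues of $T,\nu$, and $V_P,\nu_P$ for their specialisations at a point $P$. A subscript $f$ denotes specialisation at $f$.

\begin{lemma}\label{lem:image}
In a suitable basis, $\rho_\II$ takes values in $\GL_2(\II_0)$ for a closed subring $\II_0\supset\cO[[W]]$, and $\rho_\II(G_{\QQ^{\ab}})=\SL_2(\II_0)$.
\end{lemma}

\begin{proof}
Let $\II_0$ be the closed $\cO$-algebra generated by the traces, and $\mathfrak m$ its maximal ideal. As $k$ is even, $\nu$ is non-trivial modulo $p$, so $\II_0$ contains the values of $\nu_\II$ and hence $W$. By \cite{Bo} it suffices to prove surjectivity modulo $\mathfrak m^2$. If this fails, $\II_0$ has a quotient of length two over which the image of $G_{\QQ^{\ab}}$ is isomorphic to $\SL_2(\FF_q)$. This quotient is not $\cO/p^2$, because $\SL_2(\cO/p^2)\to\SL_2(\FF_q)$ does not split. It is not $\FF_q[\varepsilon]$, because $H^1(\QQ(\bar\rho_f,\mu_p)/\QQ,\ad\bar\rho_f)=0$, so that the traces would be constant. For these two facts see \cite[\S\S4.2--4.3]{LZ}.
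\end{proof}

The group $\SL_2(\II_0)$ is perfect, so it is still contained in the image over any solvable extension of $\QQ$.

The reduction of $\nu\kappa^{-1}$ has order dividing $(q-1)/2$. By Grunwald--Wang, its Teichm\"uller lift is the local component at $p$ of an even Dirichlet character of order $q-1$ which is totally ramified at some prime other than $p$. Let $M$ be the cyclic field cut out by this character. Then $M\cap\QQ(\mu_{p^\infty})=\QQ$, and $M$ has at least two places above $p$. Let $\KK$ be the maximal pro-$p$ extension of $M$. Fix also a Dirichlet character $\chi_0$ of conductor prime to $Np$, whose order is a prime not dividing $p(q^2-1)$.

From now on, $F\subset\KK$ is a number field obtained from $\QQ$ by a tower of cyclic extensions, so that automorphic base change to $F$ is available. We write $\Gamma=\Gal(F^{\cyc}/F)$, with generator $\gamma_0$. The letter $\chi$ denotes a character of $\Gal(\KK/F)$ of finite order, possibly multiplied by $\chi_0$. Since $\nu\kappa^{-1}\equiv\omega^{k-2}$ on inertia and $k$ is even,
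\begin{equation}\label{eq:c}
\text{each inertia group above $p$ has an element which fixes $\KK$ and on which $\kappa=\nu=-1$.}
\end{equation}

\subsection{Selmer complexes}

A \emph{datum} consists of $F$, $\chi$, a finite set $S$ of finite places containing those dividing $Np$ or the conductor of $\chi$, an abelian pro-$p$ quotient $G$ of $G_{F,S}$, and a choice of local conditions for $\cT=T_\II(\chi)\otimes\cO'[\chi][[G]]$:
\begin{itemize}
\item A place $v\in S$ not above $p$ is \emph{strict}, with the zero condition as in \eqref{eq:SC}, or \emph{relaxed}, with no condition.
\item A place $w\mid p$ is \emph{standard}, with the condition $R\Gamma(F_w,\sF^2\cT)$, or \emph{improved}, with this condition enlarged by the unramified cohomology of $\sF^1\cT/\sF^2\cT$.
\end{itemize}
We require $G$ to be unramified at relaxed and improved places, and $\chi$ to be unramified at improved places. The \emph{default} is that the places dividing $N$ are relaxed, those above $p$ are standard, and the rest are strict.

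Put $\II_\chi=\II\otimes_\cO\cO'[\chi]$. It is a domain, since $\II$ has a smooth rational point. The Selmer complex is perfect over $\II_\chi[[G]]$, of Euler characteristic zero, and compatible with specialisation. As $T/pT$ is absolutely irreducible, it is represented by a square matrix in degrees $1$ and $2$. Let $\sC\in\II_\chi[[G]]$ be the determinant, which is well defined up to a unit. The exact triangles which compare local conditions show that
\begin{equation}\label{eq:euler}
\begin{minipage}{0.85\textwidth}
adding a strict place $v$ to $S$ multiplies $\sC$ by $\det(1-\Fr_v\mid\cT)$, and changing $w$ from improved to standard multiplies $\sC$ by $1-\chi(\Fr_w)[\Fr_w]$.
\end{minipage}
\end{equation}

Let $\sC^\circ(\chi)$ be the determinant for $G=1$ and minimal $S$, with every $w\mid p$ at which $\chi$ is unramified improved, and default conditions elsewhere. Put $\eta_F=\sC^\circ(1)$, so that $\eta_\QQ(f)\sim\eta_f$.

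\begin{lemma}\label{lem:eta}
We have $\eta_F(f)\ne0$. If $F'/F$ is an abelian $p$-extension with character group $\Psi$, then $\eta_{F'}\sim\prod_{\psi\in\Psi}\sC^\circ(\psi)$.
\end{lemma}

\begin{proof}
After specialising at $f$ and inverting $p$, the $H^1$ of the complex defining $\eta_F$ lies in $H^1_g(F,V)=H^1_f(F,V)$. This vanishes for a non-CM Hilbert modular form \cite[Theorem B]{NT}.

Choose $S$ containing the places ramified in $F'$. The default complex $D$ over $F'$, with $G=1$, is given by a square matrix over $\II[\Gal(F'/F)]$. Hence the decomposition $D=\bigoplus D_\psi$, valid after inverting $p$ and extending scalars, respects the integral structures on determinants. To pass from $D$ and $D_\psi$ to the complexes in the statement, one adds local complexes $[U\xrightarrow{1-\Fr_v}U]$. Their determinants are trivialised by the identity of $U$, compatibly with the decomposition.
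\end{proof}

\subsection{The $p$-adic $L$-function}

Let $P$ be a point of $\II$ and $\theta$ a character of $G$. We call $(P,\theta)$ \emph{arithmetic of weight $l$} in two cases:
\begin{itemize}
\item $l=2$, the character $\theta$ has finite order, and $\nu_P\kappa^{-1}$ is non-trivial of finite order on each inertia group of $F$ above $p$;
\item $l=k$, $P=f$, and $\theta\kk^{k-2}$ has finite order.
\end{itemize}
Put
\begin{align*}
\Pet_F(P)&=\Big(\frac{(l-1)!}{\pi^l}\Big)^{[F:\QQ]}\frac{L^{Np}(F,V_P(1))}{\prod_{w\mid p}\vol(\cO_w^\times)\gamma_w(\nu_P\kappa)},\\
\Lambda_F(P,\vartheta)&=\frac{L^S(F,V_P\otimes\vartheta)}{\prod_{w\mid p}\gamma_w(\nu_P\vartheta)\prod_{v\text{ relaxed}}\gamma_v(V_P\otimes\vartheta)\prod_{w\text{ improved}}(1-\vartheta(\Fr_w))}.
\end{align*}
Such expressions are understood by meromorphic continuation along $\vartheta|\cdot|^s$.

\begin{theorem}\label{thm:measure}
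Fix a datum. If some place is improved, suppose that $\chi$ has odd order and that $\chi\theta\ne1$ for all $\theta$. There is an element $\sL\in\II_\chi[[G]]$ such that, at every arithmetic pair,
\[
\sL(P,\theta)=c_l\,\frac{\eta_F(P)}{\Pet_F(P)}\,\Lambda_F(P,\chi\theta),
\]
where $c_l\in\cO'^\times$ depends only on the datum and on $l$. After multiplying $\sL$ by a unit, we can take $\cO'$ to be independent of the strict places which are prime to $N$ and to the conductor of $\chi$.
\end{theorem}

\begin{proof}
Write $\vartheta$ for the Hecke character attached to $\chi\theta$, and also write $\nu_P$ for the smooth characters of the $F_w^\times$ attached to $\nu_P$. We ignore powers of $i$, of $2$ and of $\sqrt\ell$ for $\ell\ne p$, when they depend only on $l$. We also ignore values of $\vartheta$ at fixed ideles prime to $p$. Compact subgroups are adapted to the conductor of the additive character $e$.

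\emph{Step 1: the Eisenstein series.} We use the Siegel Eisenstein series $\mathbf E$ on $\operatorname{Sp}_4/F$ attached to a section with $\Phi(m(a)ng)=\vartheta(\det a)|\det a|\Phi(g)$. For $B=\left(\begin{smallmatrix}a&b/2\\b/2&c\end{smallmatrix}\right)$, let $\cW_B(\Phi_v)$ be the Fourier transform at $B$ of $Y\mapsto\Phi_v(w_0n(Y))$, where $Y=\left(\begin{smallmatrix}x&y\\y&z\end{smallmatrix}\right)$. Restricting $\Phi_v$ to the open orbit of $\SL_2\times\SL_2$ gives a function $\phi_v$ on $\SL_2(F_v)$. Up to signs,
\begin{equation}\label{eq:orbit}
\phi_v\left(n(x)\left(\begin{smallmatrix}0&-y\\1/y&0\end{smallmatrix}\right)n(z)\right)=\vartheta(y)|y|\,\Phi_v(w_0n(Y)).
\end{equation}
In these coordinates the Tamagawa measure is $|y|^{-3}dx\,dy\,dz$. We choose the local sections as follows.
\begin{itemize}
\item At infinity, take the standard section of weight $l$. For finite $v\notin S$, take the spherical section multiplied by $L_v(\vartheta|\cdot|)L_v(\vartheta^2)$.
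\item At a strict place, take the section supported on the open orbit for which $\phi_v$ is the indicator function of $\SL_2(\cO_v)$ if $v\nmid N$, and of $\Gamma_0(v^n)$, with $n$ large, if $v\mid N$.
\item At a relaxed place, apply the normalised intertwining operator to the strict section for $\vartheta^{-1}|\cdot|$. By the local functional equations of \cite{LR}, this divides the doubling integral for a representation $\sigma$ by $\gamma_v(\ad\sigma\otimes\vartheta)$. It divides $\cW_B$ by $\gamma_v(\vartheta\varepsilon_B)$, up to a unit times a value of $\vartheta_v$. Here $\varepsilon_B$ is the character of $F(\sqrt{b^2-4ac})$.
\item At $w\mid p$, take the section supported on the big cell for which $\cW_B=(\vartheta\nu_P)(b)$ if $a,c\in p\cO_w$ and $b\in\cO_w^\times$, and $\cW_B=0$ otherwise. If $w$ is improved, divide it by $1-\vartheta(\Fr_w)$.
\end{itemize}

\emph{Step 2: Fourier coefficients.} We evaluate at elements whose components at $p$ lie in the Siegel parabolic; these determine $\mathbf E$. Only non-singular $B$ occur, and $\varepsilon_B$ is split at $p$. The $B$-th coefficient is the product of $L^S(\vartheta\varepsilon_B)$, the $\cW_B(\Phi_v)$ for $v\in S$ and $v\mid\infty$, and finitely many Laurent polynomials in the $\vartheta(\Fr_v)$, $v\notin S$, with $p$-integral coefficients \cite{Sh2}.

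The $L$-value has a trivial zero unless $B$ is definite at every real place. For definite $B$, the archimedean factor at the identity vanishes if $B<0$, and is $\pi^2e^{-2\pi\tr B}$ if $B>0$. This is the formula of \cite{Sh1} with parameters $(\frac32,\frac32-l)$. So $\mathbf E$ is regular at our point and is a holomorphic form.

After division by $\pi^{2[F:\QQ]}$, each coefficient is interpolated by an element of $\II_\chi[[G]]$. We check this factor by factor.
\begin{itemize}
\item For the $L$-value, use Deligne--Ribet \cite{DR}. By \eqref{eq:c}, $\chi\varepsilon_B\not\equiv\omega$, so the smoothing factor can be chosen to be a unit. The extra denominators at relaxed and improved places only restore Euler factors at which the character is unramified.
\item At $p$, the factor is the value at $b$ of the restriction of $\chi\theta\nu_P\kappa^{-1}$ to inertia.
\item For the sections supported on the open orbit, $\cW_B$ is a stable integral. So it is a finite sum of values of $\vartheta_v$, with coefficients in $\ZZ[\ell^{-1/2},\mu_{\ell^\infty}]$, where $v\mid\ell$.
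\end{itemize}
In the last case, substituting $Y\mapsto tY$ in \eqref{eq:orbit} shows that $t\in\ZZ_\ell^\times=\Gal(\QQ(\mu_{\ell^\infty})/\QQ)$ multiplies $\cW_B$ by $\vartheta_v(t)^{\pm1}$. So one ring $\cO'$ serves for all $B$. When $\chi$ is unramified at $v$, dividing by the Gauss sum at $v$, which is a unit of $\cO'[[G]]$, removes the roots of unity. This will give the last assertion.

Let $\mathbb T$ be the $\II$-algebra generated by the spherical Hecke operators of $\SL_2$ outside $S$. For $t\in\mathbb T$, restrict $\pi^{-2[F:\QQ]}\mathbf E$ to $\SL_2\times\SL_2$, apply $t$ in the first variable, and take the $q$-expansion coefficient of index $(p^{2m},p^{2m})$. This is a finite sum of terms as above, so it is interpolated by some $\mathcal E_m(t)\in\II_\chi[[G]]$. Let $\mathcal E(t)$ be the limit of $\mathcal E_{n!}(t)$ along a non-principal ultrafilter.

\emph{Step 3: the spectral expansion.} Fix an arithmetic pair. The restriction of $\mathbf E$ has level one outside $Np$, including at the other places of $S$. Decomposing it under $\mathbb T$ gives a finite sum
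\begin{equation}\label{eq:spec}
\mathcal E(t)(P,\theta)=\sum_\sigma J_\sigma\,t(\sigma).
\end{equation}
The limit in $m$ applies the ordinary projector. Moreover, $\operatorname{diag}(a,a^{-1})$ with $a\in\cO_w^\times$ acts in the first variable by $\nu_P(a)$. So a cuspidal $\sigma$ with $J_\sigma\neq0$ is nearly ordinary, and inertia at $w$ acts on $\sF^2\ad\rho_\sigma$ by $\nu_P$.

Let $\sigma$ be the generic member of the packet attached to the base change of $P$. The packet is determined by its Hecke eigenvalues, and $\sigma$ occurs once \cite{Ra}. By the doubling identity \cite{GPR}, the $\sigma$-part of the restriction is the kernel of the operator $\sigma(\phi)$. A place $v\notin S$ contributes the scalar $\vol(\SL_2(\cO_v))L_v(V_P\otimes\vartheta)$. The formula for Whittaker coefficients on $\SL_2$ \cite[(1.2)]{LM}, whose constant is $1$ as $P$ has no self-twist, shows that the Whittaker coefficient of this kernel in both variables is
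\[
\frac{L^S(V_P\otimes\vartheta)}{L^S(V_P(1))}\prod_{v\in S\text{ or }v\mid\infty}J_v,\qquad J_v=\int_{F_v}\tr\big(\sigma_v(n(u))\sigma_v(\phi_v)\big)\,e(-u)\,du .
\]

\emph{Step 4: the local factors.} At a strict place $v\nmid N$ we have $J_v=L_v(V_P(1))^{-1}$. Let $v\mid N$ be strict. The conductor at $v$ is bounded in the family, so for large $n$ the indicator function of $\cO_v^{\times2}$ in the Kirillov model is fixed by $\Gamma_0(v^n)$. Pairing a fixed vector with it gives $\vol(\cO_v^{\times2})$ times the value at $1$. Hence $J_v=\vol(\Gamma_0(v^n))/\vol(\cO_v^{\times2})$, which is a factor we ignore. A relaxed place contributes the further factor $\gamma_v(V_P\otimes\vartheta)^{-1}$.

At a real place, $\sigma_v(\phi_v)$ acts on the lowest weight vector by $\pi^2\int_0^\infty\cosh(r/2)^{-3}\sinh r\,dr=4\pi^2$. The integral over $u$ is $\int(1-iu/2)^{-l}e(-u)\,du=(4\pi)^le^{-4\pi}/(l-1)!$. After our normalisation, each real place therefore contributes $\pi^l/(l-1)!$.

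Let $w\mid p$. Let $\widehat\xi$ be the Fourier transform of the function $\vartheta\nu_P$ on $\cO_w^\times$, extended by zero. The character formula for the principal series and \eqref{eq:orbit} show that the contribution of $w$ to the coefficient of index $(p^{2m},p^{2m})$ is
\[
|p|_w^{2m(1-l)}\int\vartheta(y)\widehat\xi(y)\,\mathcal K(p^{2m}y)\,\frac{dy}{|y|},\qquad \mathcal K(y)=\int\nu_P(t)\,e\big(-y(t+t^{-1})\big)\frac{dt}{|t|}.
\]
As $\nu_P\ne1$, for small $y$ we have $\mathcal K(y)=\pm\gamma_w(\nu_P|\cdot|)\nu_P(y)\pm\gamma_w(\nu_P^{-1}|\cdot|)\nu_P^{-1}(y)$. The number $|p|_w^{1-l}\nu_P(p)$ is a $p$-adic unit, and $|p|_w^{1-l}\nu_P^{-1}(p)$ has positive valuation. So only the first term survives in the limit. By Tate's local functional equation, the limit is
\begin{equation}\label{eq:atp}
\pm\frac{\gamma_w(\nu_P|\cdot|)}{\gamma_w(\vartheta\nu_P)}\int\cW_B\cdot(\vartheta\nu_P)^{-1}(b)\,db=\pm\vol(\cO_w^\times)\frac{\gamma_w(\nu_P|\cdot|)}{\gamma_w(\vartheta\nu_P)}.
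\end{equation}
Altogether $J_\sigma=\Lambda_F(P,\chi\theta)/\Pet_F(P)$.

\emph{Step 5: isolating the family.} Let $R$ be the universal deformation ring of $\bar\rho_f|_{G_F}$ over $\II$, for deformations unramified outside $Np$, of determinant $\det\rho_f$, and nearly ordinary with inertia acting on $\sF^2\ad$ by $\nu_\II$. It exists by \eqref{eq:c}. Let $\wp$ be the kernel of the map $R\to\II$ given by $\rho_\II$. For a finite $\II$-module $U$, the group $\operatorname{Hom}(\wp/\wp^2,U)$ is the $H^1$, with coefficients in $U$, of the complex defining $\eta_F$. So $\eta_F$ generates the Fitting ideal of $\wp/\wp^2$. It therefore lifts to an element $r$ of the Fitting ideal of $\wp$, and $r\wp=0$.

The map $\mathbb T\to R$ given by traces of the adjoint has dense image. Indeed $\ad\bar\rho_f$ is absolutely irreducible, so its deformation ring is generated by traces; and this ring surjects onto $R$, as $\mathfrak{so}_3$ is a summand of $\mathfrak{gl}_3$. Choose $t_n\in\mathbb T$ tending to $r$ in $R$, and to $0$ in the completions at the countably many other maximal ideals which occur in \eqref{eq:spec}. These include the Eisenstein ones. Since $r\wp=0$, any limit point $\sL$ of $\mathcal E(t_n)$ has $\sL(P,\theta)=\eta_F(P)J_\sigma$, with $\sigma$ as in Step 3.
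\end{proof}

The pairs of weight $2$ are Zariski dense, so $\sL$ satisfies \eqref{eq:euler} up to units. If $G=\Gamma$, then $\sL_f\ne0$, by the functional equation and the non-vanishing of $L$-functions of $\GL_3$ on $\operatorname{Re}s\ge1$. For $\psi\ne1$ of $p$-power order, we define $\sL^\circ(\psi)$ using the same datum as for $\sC^\circ(\psi)$.

\subsection{Bad primes and a trivial zero}

Here $G=\Gamma\times G_1$, with $G_1$ finite and unramified at $Np$. For $v\mid N$, let $E_v$ interpolate $L_v(V\otimes\chi\theta)^{-1}$ if $v$ is strict, and $L_v(V(1)\otimes(\chi\theta)^{-1})^{-1}$ if $v$ is relaxed. Let $\sC^{\pr}$ be the determinant of the Selmer complex of $f$ with the unramified condition at all $v\mid N$.

\begin{lemma}\label{lem:prim}
We have $\sC_f\sim\sC^{\pr}\prod_{v\mid N}E_v$. There is $\sL^{\pr}\in\cO'[\chi][[G]]$, independent of the conditions at $N$, such that $\sL_f\sim\sL^{\pr}\prod_{v\mid N}E_v$.
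\end{lemma}

\begin{proof}
The first statement follows from the triangles comparing the local conditions. By interpolation, $\sL_f/\prod E_v$ is independent of the conditions, up to a unit. The strict and relaxed versions of $E_v$ have no common zero, because Frobenius eigenvalues on $V(\chi)^{I_v}$ have complex absolute value at most $1$. Choosing the condition at each $v$ separately, we see that the quotient has no pole at any character of $G$. Finally, each $E_v$ is a non-zero-divisor modulo $p$, so the quotient is integral.
\end{proof}

Suppose that $F\supset M$ and $w\mid p$. Then $\nu\kappa^{-1}\kk^{2-k}$ is unramified on $G_{F_w}$. It sends $\Fr_w$ to an element $c_w\in1+p\cO$ of infinite order.

\begin{lemma}\label{lem:zero}
If $F\supset M$ and $\chi=1$, then the specialisation of $\sL_f$ at the character $\kk^{2-k}$ of $\Gamma$ is divisible by $1-c_w[\Fr_w]$ in $\cO'[G_1]$.
\end{lemma}

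\begin{proof}
At these points $\vartheta\nu_P$ is unramified at $w$. Repeat the proof of Theorem \ref{thm:measure} over $\cO'[G_1]$, taking $\cW_B=1$ at $w$ for all $b\in\cO_w$ and $a,c\in p\cO_w$. Step 2 still applies, because there is another place above $p$. The integral in \eqref{eq:atp} is divided by $1-c_w^{-1}\theta_1(\Fr_w)^{-1}$, where $\theta_1$ is the character of $G_1$.
\end{proof}

\subsection{Base change}

\begin{proposition}\label{prop:bc}
Fix a datum with default conditions. Let $F'/F$ be an abelian $p$-extension unramified outside $S$, with character group $\Psi$. Let $\sL_{F'}$ belong to the restriction of the datum to $F'$, and $\sL_{\chi\psi}$ to its twist by $\psi$. Then
\[
\sL_{F'}\prod_{\psi\ne1}\sL^\circ(\psi)\ \sim\ \prod_{\psi\ne1}\sC^\circ(\psi)\prod_{\psi\in\Psi}\sL_{\chi\psi}.
\]
\end{proposition}

\begin{proof}
We compare values in weight $2$. Write $\Lambda^\circ$ for the values attached to the data defining $\sC^\circ$. The functional equation shows that $\Lambda^\circ_F(P,1)=\Pet_F(P)$, up to a unit independent of $P$. Indeed, a real place has $\gamma$-factor $\pm1/2\pi^2$, and at $w\mid p$ the quotient $\gamma_w(|\cdot|^s)/(1-\mathrm Nw^{-s})$ takes the value $\vol(\cO_w^\times)^{-1}$ at $s=0$. The same holds over $F'$.

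Both $\Lambda$ and $\Lambda^\circ$ are inductive up to constant roots of unity. Hence $\Pet_{F'}(P)$ equals $\Pet_F(P)\prod_{\psi\ne1}\Lambda_F^\circ(P,\psi)$, up to a constant unit. Now substitute this and Lemma \ref{lem:eta} into Theorem \ref{thm:measure}.
\end{proof}

\section{Adjoining tame variables}

\subsection{Systems of auxiliary primes}

\begin{definition}
A \emph{system} $\Theta$ over $F$ consists of a group $H\cong\Zp^d$, written multiplicatively and given with a basis; a finite set $Q$; and, for each $n\geq1$, distinct places $v_n\nmid Np$ for $v\in Q$ and a character $\Theta_n:G_F\to H/H^{p^n}$ unramified outside them. We require that:
\begin{itemize}
\item $\mathrm Nv_n\equiv1\pmod{p^n}$, the matrix $\bar\rho_f(\Fr_{v_n})$ is not scalar, and $\chi_0$ is unramified and non-trivial at $v_n$;
\item the image of inertia at $v_n$ is generated by a basis element $y_v$, and every basis element occurs.
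\end{itemize}
\end{definition}

Let $\chi$ be unramified at the $v_n$. Take the datum with $G=\Gamma\times H/H^{p^n}$, minimal $S$ and default conditions. The Selmer complexes are represented by matrices of bounded size, and $\cO'$ is independent of $n$. Taking limits along a non-principal ultrafilter, we obtain a complex and elements
\[
\sL,\ \sC\in\II_\chi[[\Gamma\times H]],\qquad \sL^{\pr},\ \sC^{\pr}\in\cO'[\chi][[\Gamma\times H]].
\]
By compactness, divisibilities and relations $\sim$ pass to the limit.

We define global and local cohomology with finite coefficients by the same limits, and in general by inverse limits and extension of scalars. For fixed finite coefficients the groups have bounded order. So long exact sequences, Euler characteristic formulae and Poitou--Tate duality remain valid.

An \emph{elementary extension} $\Theta'$ of $\Theta$ adds one element $v$ to $Q$ and one basis element $y=y_v$ to $H$. Let $x\in H$, $g$ and $c$ be the limits of the images of $\Fr_{v_n}$ under $\Theta_n$, $\rho_\II$ and $\chi$. We call $g$ the \emph{type} of $v$, and call it \emph{elliptic} if its reduction has order $q+1$. By \eqref{eq:euler},
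\begin{equation}\label{eq:restr}
\sL'|_{y=1}\sim E\sL,\qquad \sC'|_{y=1}\sim E\sC,\qquad E=\det(1-cx\ad g),
\end{equation}
and likewise for $\sL^{\pr}$ and $\sC^{\pr}$. If $g$ is elliptic and $\chi$ factors through $\Gal(\KK/F)$, then $E\sim1-cx$.

An \emph{extension} is a chain of elementary extensions with $x\ne1$. Then each $E$ is non-zero modulo the uniformizer of the coefficients, and can be cancelled in \eqref{eq:restr}.

A \emph{point} $z$ is either a continuous $\overline{\QQ}_p$-valued character of $\Gamma\times H$, or the tautological character $z_0$ of $\Gamma$ with values in $\FF((\gamma_0-1))$, for a large finite field $\FF$. Points extend to $\Theta'$ by $z(y)=1$. Let $V_z$ be the twist of $T$ by $\chi z$, over the field of values of $z$. We call $z$ \emph{good} if $z=z_0$, or if $z|_H\ne1$ and $\chi z|_{G_{F_w}}\notin\{1,\nu,\nu^{-1}\kappa\}$ for all $w\mid p$.

\subsection{Choosing the primes}

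\begin{lemma}\label{lem:cheb}
Fix $x\in H$, a residually non-scalar $g\in\SL_2(\cO[[W]])$, and $\tau\in G_{F(\mu_{p^\infty})}$. Fix unramified characters $\phi_u:G_{F_u}\to\Zp$, for $u\mid Np$ and $u\in Q$. There is an elementary extension with parameters $x,g$ whose new coordinate restricts to $\phi_u$ at each $u$. Its Frobenius can be made to agree with $\tau$ on any given finite abelian extension of $F$ in $\KK$ unramified at $Q$.

Suppose also that we are given non-zero classes in $H^1(F,V_z)$ or $H^1(F,V_z^*(1))$, at good points with $\chi(\tau)z(x)=1$: finitely many in characteristic $0$, or two at $z_0$. Then we can arrange that they are all non-zero at the new place.
\end{lemma}

\begin{proof}
Fix $n$. Enlarge the set of places $u$ to a set $S_n$ which generates the class group, with $\phi_u=0$ at the added places. Then $\sum\phi_u$ defines a map from the $S_n$-units to $\ZZ/p^n$. By class field theory, the new coordinate exists if the $p^n$-th power residue symbol at $v_n$ is the negative of this map. This is a condition on $\Fr_{v_n}$ in a Kummer extension of $F(\mu_{p^n})$. Since $\omega\ne1$, that extension has the maximal possible degree and is linearly disjoint from $F^{\ab}$ over $F(\mu_{p^n})$.

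The abelian conditions are independent, because the image of $\Theta_n$ is generated by inertia and the order of $\chi_0$ is prime to the other degrees. By Lemma \ref{lem:image} we can impose the condition on $\rho_\II$ as well. Let $\tau_n$ satisfy all the conditions. We may multiply it by any $\sigma$ which fixes the compositum $\Omega$ of $F^{\ab}$, $F(\rho_\II)$ and the Kummer extension.

Let $T_z$ be the natural lattice in $V_z$ or $V_z^*(1)$, and $\varpi$ a uniformizer. The group $H^1(\Omega/F,T_z/\varpi^j)$ has exponent bounded independently of $n$ and $j$. Indeed, the Kummer part contributes nothing, as it commutes with $\SL_2(\II_0)$. The remaining quotient has a central element acting by a fixed scalar different from $1$: an inertia element at $Q$ if $z|_H\ne1$, and an element of scalar image under $\rho_\II$ and infinite order in $\Gamma$ if $z=z_0$.

Since $T_z/\varpi$ is irreducible, each given class therefore defines a homomorphism from $G_\Omega$ to the free rank one module $T_z/(\tau_n-1,\varpi^j)$ which takes a value of bounded valuation. Consider the proportion of $\sigma$ for which the value of the class at $\sigma\tau_n$ is divisible by $\varpi^b$ in this module. For large $b$ it is at most $1/p$, and in characteristic $0$ it tends to zero with $b$, uniformly in $n$. So one $\sigma$ serves for all the classes, with $b$ fixed. Now apply Chebotarev's theorem.
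\end{proof}

Unless we say otherwise, we take $\tau=1$, $\phi_u=0$ and $g$ elliptic.

We call $\Theta$ \emph{ample} if the local Galois group at each $v\in Q$ has image of rank $2$ in $H$, and the $\Fr_u$ for $u\mid Np$ form part of a basis of $H$. By suitable choices of the $\phi_u$, every system with $d\ge1$ has an ample extension. Extensions of ample systems are ample.

\subsection{Orders of vanishing}

In the rest of \S4, either $\chi=1$, or $\chi$ factors through $\Gal(\KK/F)$ and all types are elliptic. Then $\dim H^0(F_v,V_z)\le1$ for $v\in Q$. Let $Q(z)$ be the set of $v$ for which this dimension is $1$.

Let $\lambda:H\to\Zp$ be a homomorphism with $\lambda(y_v)\in\Zp^\times$ for all $v\in Q(z)$. Let $\Sel_\lambda(z)$ be the Selmer group of $V_z$ with the condition $\sF^2$ at $p$, the line $H^0(F_v,V_z)\cup(\lambda\circ\Theta)$ at $v\in Q(z)$, and the unramified condition elsewhere.

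\begin{lemma}\label{lem:order}
The order of $\sC^{\pr}(z(1+t)^\lambda)$ at $t=0$ is at least $|Q(z)|$. Suppose that $z$ is good. Then equality holds if and only if $\Sel_\lambda(z)=0$. If this group is non-zero and $\chi(\tau)z(x)=1$, the extension in Lemma \ref{lem:cheb} can be chosen to lower its dimension by one, where we put $\lambda(y)=1$. This can be done for finitely many points of characteristic $0$ at once.
\end{lemma}

\begin{proof}
Let $U=V_z((t))/V_z[[t]]$, with the action twisted by $(1+t)^\lambda$. The order is the dimension of the $H^1$ of the Selmer complex with coefficients in $U$. This space contains $\bigoplus_{v\in Q}H^0(F_v,U)$, which has dimension $|Q(z)|$ by the condition on $\lambda$.

If $z$ is good, the quotient is the group of global classes which satisfy the local conditions and are trivial at $Q$. We have $H^1(F,U)[t]=H^1(F,V_z)$. At $v\in Q(z)$, the kernel of $H^1(F_v,V_z)\to H^1(F_v,U)$ is the line in the definition of $\Sel_\lambda(z)$. At $w\mid p$ we have $H^0(F_w,U/\sF^2)=0$. At the remaining places the unramified conditions correspond, and for $z_0$ the local cohomology vanishes. So the $t$-torsion in the quotient is $\Sel_\lambda(z)$.

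As $z$ is good, the Euler characteristic formula shows that $\Sel_\lambda(z)$ and its dual Selmer group have the same dimension. Choose the new place $v$ so that a class in each is non-zero there. The group $H^1(F_v,V_z)$ is the direct sum of the unramified line and the new line. By global duality, relaxing the condition at $v$ does not enlarge $\Sel_\lambda(z)$. So the new Selmer group is the kernel of localisation at $v$ on the old one.
\end{proof}

For $\chi=1$ we call $\Theta$ \emph{regular} if $\Sel_{\lambda_0}(z_0)=0$, where $\lambda_0$ sends each basis element to $1$. Then $\sC^{\pr}\not\equiv0\pmod p$. By Lemma \ref{lem:order}, every system with $d\ge1$ has a regular extension. In the same way, for any $\chi$ as above it has an extension with $\sC^{\pr}\ne0$.

\subsection{Joining the components}

Here we invert $p$, and enlarge the coefficients so that all irreducible factors are absolutely irreducible. Subscripts $0,1,2$ refer to systems $\Theta_0,\Theta_1,\Theta_2$.

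\begin{proposition}\label{prop:join}
Let $\chi$ have $p$-power order, and let $\Theta_0$ be ample with $\sC_0^{\pr}\ne0$. There are an extension $\Theta_1$ by elliptic places, which is regular if $\chi=1$, and a set $\cH$ of irreducible factors of $\sC_1^{\pr}$, with the following properties.
\begin{enumerate}[(i)]
\item Each $h\in\cH$ vanishes at all characters of $\Gamma\times H_0$.
\item Let $\epsilon$ be a character of $\Gamma$ of finite order, and fix a sign; if $\chi\ne1$, take $\epsilon=1$ and the sign $+$. If each $h\in\cH$ divides $\sL_1^{\pr}((\epsilon z)^{\pm1})$, then $\sC_0^{\pr}$ divides $\sL_0^{\pr}((\epsilon z)^{\pm1})$.
\item Fix $\tau$, and put $c=\chi(\tau)$. For $x\in H_1$ outside a closed nowhere dense set, no $h\in\cH$ divides $1-cx$. Moreover, for each allowed type $g$ there is an elementary extension $\Theta_2$ with parameters $x,g,\tau$ such that each $h\in\cH$ has a zero $z_h$ with
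\[
c\,z_h(x)=1,\qquad \frac{\partial\sC_{2,f}}{\partial y}(z_h)\ne0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Call a point \emph{plain} if it is good and $Q(z)=\varnothing$. In an ample system the points which are not plain lie in finitely many cosets of codimension $2$, each defined by prescribing $z$ on a subgroup of rank $2$. So we can choose a finite set $Z$ of plain points meeting every component of $\sC_0^{\pr}=0$. Choose $x_0\in H_0$ with $z(x_0)\ne1$ for all $z\in Z$.

We adjoin places in \emph{pairs}. The first has Frobenius $x_0$ and new variable $x_i$. The second has Frobenius $x_i$ and new variable $y_i$. For $z\in Z$, only the second lies in $Q(z)$. By \eqref{eq:restr}, a pair raises the multiplicity of $\sC^{\pr}$ at $z$ by at most one. Applying Lemma \ref{lem:order} to each $z$ in turn, we reach a system with $r$ pairs in which the multiplicity at every $z\in Z$ is at most $r$. If $\chi=1$, we make the system regular by adding places with Frobenius $x_0$; this does not raise these multiplicities. Call the result $\Theta_1$. Let $\cH$ be the set of factors of $\sC_1^{\pr}$ which vanish at some point of $Z$.

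By \eqref{eq:euler}, $\sC_1^{\pr}$ vanishes on each $D_i=\{x_i=y_i=1\}$. A factor which vanishes on $j$ of the $D_i$ lies in the product of their ideals, so it has multiplicity at least $j$ at each $z\in Z$. As the total multiplicity is at most $r$, each $h\in\cH$ is a simple factor and vanishes on some $D_i$. Moreover, the hypersurface $\sC_1^{\pr}=0$ is smooth at a general point of each $D_i$. This proves (i).

In the situation of (ii), $\sC_1^{\pr}$ divides $\sL_1^{\pr}((\epsilon z)^{\pm1})$ in the local ring at each point of $Z$. Set the added variables equal to $1$, in reverse order, and cancel the factors $E$ in \eqref{eq:restr}. These change only by units under $z\mapsto(\epsilon z)^{\pm1}$. We obtain the same divisibility for $\Theta_0$ at the points of $Z$, and hence along every component of $\sC_0^{\pr}=0$.

For (iii), take $x$ independent of each of the rank $2$ subgroups mentioned above, now for $\Theta_1$. Require also that each $D_i\cap\{cx=1\}$ contains a smooth point of $\sC_{1,f}=0$. These conditions exclude finitely many subgroups of $H_1$ of smaller rank. At such a point on $h=0$, the set $\{h=0,\ cx=1\}$ has codimension $2$. The points of $\{cx=1\}$ which are not plain have codimension at least $3$. So $\{h=0,\ cx=1\}$ contains a plain point $z_h$ at which $\sC_{1,f}=0$ is smooth. The Selmer group at $z_h$ is then one-dimensional. Apply Lemma \ref{lem:order} at all the $z_h$, with $\lambda=0$ on $H_1$.
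\end{proof}

\section{Comparing the two divisors}

In this section $\chi=1$. We write $\mu(\cdot)$ for the least valuation of a coefficient of a power series, and $\Nm$ for the norm from $\II$ to $\cO[[W]]$.

\subsection{Characters of finite order}

Let $\Theta$ be regular and $n_0$ large. Call $\lambda:\Gamma\times H\to\Zp$ \emph{steep} if $\lambda(\gamma_0)=1$ and $\lambda$ maps each basis element of $H$ into $p^{n_0}(1+p\Zp)$. For $\zeta\in\mu_{p^\infty}$, the point $\psi=\zeta^\lambda$ defines a character of $G_F$ at each large level $n$. We write $\sL^\circ(\psi)$ and $\sC^\circ(\psi)$ for the resulting limits.

If $\psi|_H\ne1$, these characters ramify at $Q$ and at every $w\mid p$, so the limits are $\sL(\psi)$ and $\sC(\psi)$. Otherwise $\psi$ is one of finitely many characters of $\Gamma$. Since $\sL_{F'}$ is integral, Proposition \ref{prop:bc} gives, for any finite group $\Psi$ of such points,
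\begin{equation}\label{eq:key}
\prod_{1\ne\psi\in\Psi}\sL^\circ(\psi)\quad\text{divides}\quad\prod_{1\ne\psi\in\Psi}\sC^\circ(\psi)\cdot\prod_{\psi\in\Psi}\sL(\psi z).
\end{equation}
This holds over $\II$, without inverting $p$.

\begin{lemma}\label{lem:nonzero}
For $\lambda$ steep and $\psi=\zeta^\lambda\ne1$, both $\sC^\circ(\psi)$ and $\sL^\circ(\psi)$ are non-zero at $f$. The restriction of $\sC_f$ to $\lambda$ is non-zero modulo $p$.
\end{lemma}

\begin{proof}
If $\psi|_H=1$, use Lemma \ref{lem:eta} for $\sC^\circ$. Otherwise write $\lambda|_H=p^{n_0}\lambda'$. By Lemma \ref{lem:order}, substituting $(1+t)^{\lambda'}$ on $H$ turns $\sC^{\pr}$ into $t^{|Q|}\delta(\gamma_0,t)$, with $\delta(\gamma_0,0)\not\equiv0\pmod p$. The Weierstrass degree $e$ of $\delta(\gamma_0,0)$ is bounded as $\lambda'$ varies, by compactness. We take $p^{n_0}$ larger than this bound. At $\psi$ we have $|t|=|\zeta-1|^{p^{n_0}}$, so $|\delta|=|\zeta-1|^e$. The relaxed factors $E_v$ do not vanish at $\psi$. This proves the statements about $\sC$.

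Proposition \ref{prop:bc} also gives \eqref{eq:key} with the last product formed from the element attached to $\chi_0$. That element is non-zero at $f$: its restriction to $\Gamma$ is a non-zero $p$-adic $L$-function times Euler factors at $Q$, and these are units because $\chi_0(\Fr_{v_n})\neq1$. So $\sL^\circ(\psi)$ is non-zero at $f$.
\end{proof}

In particular $\sL\ne0$ for a regular system. By \eqref{eq:restr}, the integer $\mu(\Nm\sL)$ does not increase in extensions. We call a system \emph{minimal} if it is finite and does not decrease in any extension. Every system with $d\ge1$ has a minimal extension, and extensions of minimal systems are minimal.

\subsection{A rigidity argument}

\begin{proposition}\label{prop:rigid}
Let $\Theta_0$ be ample, regular and minimal. There are a sign and a character $\epsilon$ of $\Gamma$ of finite order such that $\sC_0^{\pr}$ divides $\sL_0^{\pr}((\epsilon z)^{\pm1})$ after inverting $p$.
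\end{proposition}

\begin{proof}
Take $\Theta_1$, $\cH$ and $x$ as in Proposition \ref{prop:join}, with $\tau=1$ and $\lambda_0(x)\in\Zp^\times$. Put $\widetilde\sL_1=p^{-\mu}\Nm\sL_1$, where $\mu=\mu(\Nm\sL_1)$. Then $\Xi=\widetilde\sL_1\Nm\sC_1$ is non-zero modulo $p$. We shall use twice the fact that a non-zero element of $\FF[[\Gamma\times H_1]]$ has non-zero restriction to $\lambda$ for $\lambda$ in a dense open set.

\emph{Step 1: the last prime.} There is a non-empty open set $\mathcal N$ of steep $\lambda$ on which
\[
\Xi(W,(1+t)^\lambda)\equiv t^{e_1}\big(W^{e_2}\cdot\text{unit}+t(\cdots)\big)\pmod p
\]
with fixed $e_1,e_2$. Consequently
\begin{equation}\label{eq:size}
|\Xi(W,(1+t)^\lambda)|=|t|^{e_1}|W|^{e_2}\qquad\text{if }|t|<|W|^{e_2}\text{ and }|p|<|t|^{e_1}|W|^{e_2}.
\end{equation}
Choose an odd integer $b>2e_2p^{n_0}$. Let $\Theta_2$ be given by Proposition \ref{prop:join}(iii) for $g=\left(\begin{smallmatrix}1&1\\W^b&1+W^b\end{smallmatrix}\right)$. Its Euler factor is $E=(1-x)D$, where
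\[
D=(1-x)^2-xW^b(4+W^b).
\]
The discriminant of $D$ in $x$ has odd order at $f$. So $D$ is prime over $\II$, after any extension of coefficients. It is also prime modulo $p$ over $\cO'[[W]]$.

We have $|\lambda(x)|=|p|^{n_0}$. Hence $|W|^b=|1-x|^2$ implies $|t|<|W|^{e_2}$, both in characteristic $p$ and when $1+t$ is a root of unity of large order. In particular $D\nmid\Xi$ modulo $p$.

Let $\mathfrak n$ be the prime $(p,D,y-1)$ of $\cO'[[W]][[\Gamma\times H_2]]$. Let $\cR$ be obtained from $\II_1[[\Gamma\times H_2]]$, where $\II_1=\II\otimes\cO'$, by localising and completing at $\mathfrak n$. Both $\sC_1$ and $1-x$ are units in $\cR$. So $(p,y-1,\sC_2)$ is a system of parameters of this Cohen--Macaulay ring. Hence $\cR/\sC_2$ is finite and free over $\mathcal A[[y-1]]$, where $\mathcal A$ is a Cohen ring of the residue field of $\mathfrak n$.

Write $\sL^\pm(z)=\sL(z^{\pm1})$. Let $\epsilon$ be a character of $\Gamma\times H_1$ of finite order, and $y_0\in\mu_{p^\infty}$. Call $(\pm,\epsilon,y_0)$ \emph{special} if $\sC_2(z,y_0)$ and $\sL_2^\pm(\epsilon z,y_0)$ generate a proper ideal in the corresponding specialisation of $\cR[1/p]$.

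If the triple is not special, then these two elements generate, before localisation, an ideal containing $p^j\varphi$. Here $\varphi$ is a power series in $W$ and $z$ whose reduction is prime to $D$. The resultant in $W$ of the reductions of $\varphi$ and $D$ is non-zero. There are countably many triples, so by Baire's theorem we can fix $\lambda\in\mathcal N$ on which all these resultants have non-zero restriction.

\emph{Step 2: for each $m\ge1$ there is a special triple $(\pm,\xi^\lambda,y_0)$, with $\xi\in\mu_{p^\infty}$ and $y_0$ of order $p^m$.} Fix $y_0$ of order $p^m$. Let $\zeta$ run through roots of unity of order tending to infinity, and put $\psi=(\zeta^\lambda,y_0)$.

By minimality, $p^{-\mu}\Nm\sL_2$ is integral. At $\psi$ it is a power series in $W$, congruent modulo $y_0-1$ to a unit times $E^{\operatorname{rk}\II}\widetilde\sL_1$. By \eqref{eq:size}, the supremum norm of the latter on the circle $|W|^b=|1-\psi(x)|^2$ tends to $1$. It has zeros on that circle. Comparing Newton polygons, $\Nm\sL_2(\psi)$ has a zero on the circle too. We obtain points $P$ of $\II$ with
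\[
\sL_2(P,\psi)=0,\qquad |W(P)|\to1,\qquad |D(P,\psi)|\le\delta,
\]
where $\delta<1$ denotes a constant independent of $\zeta$.

Apply \eqref{eq:key} to $\Theta_2$ and the group generated by $\psi$; its proof is unchanged. For $a$ with $\psi^a|_{H_1}\neq1$, the element $\sC^\circ(\psi^a)$ is now $\sC_2(\psi^a)$ if $p^m\nmid a$, and $\sC_1(\psi^a)$ otherwise. The series $\sL_2(P,\cdot)$ vanishes identically for only finitely many $P$. So, once $\zeta$ has large order, $\sC^\circ(\psi^a)$ vanishes at $P$ for some $a$.

By Lemma \ref{lem:nonzero}, the powers $\psi^a$ of bounded order account for only finitely many $P$. For the other powers, \eqref{eq:size} shows that $\sC_1(P,\psi^a)\ne0$. Hence $p^m\nmid a$ and $\sC_2(P,\psi^a)=0$. Now \eqref{eq:size} gives $|\sC_1(P,\psi^a)|\to1$, and \eqref{eq:restr} gives $|D(P,\psi^a)|\le\delta$, after enlarging $\delta$. Since $D/x$ is $x+x^{-1}$ plus a function of $W$, subtraction gives
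\[
|1-\psi(x)^{a-1}|\cdot|1-\psi(x)^{a+1}|\le\delta .
\]
So $\xi=\zeta^{\pm1-a}$ has bounded order for one choice of sign. Passing to a subsequence, we may fix the sign and $\xi$, and we have $a\equiv\pm1\pmod{p^m}$.

The point $(P,\zeta^{a\lambda})$ is then a common zero of $\sC_2(z,y_0^{\pm1})$ and $\sL_2^\pm(\xi^\lambda z,y_0^{\pm1})$. Suppose that $(\pm,\xi^\lambda,y_0^{\pm1})$ is not special. Then its series $\varphi$ vanishes at this point. By the choice of $\lambda$, a fixed power of $t$ lies in the ideal generated by a uniformizer and the restrictions of $\varphi$ and $D$ to $\lambda$. This bounds $|\zeta^a-1|$ away from $1$, which is a contradiction.

\emph{Step 3: passing to $y=1$.} Fix a sign which occurs for infinitely many $m$. Treat $\xi-1$ as a formal variable. Let $\mathcal F(\xi,y)\in\mathcal A[[\xi-1,y-1]]$ be the determinant of multiplication by $\sL_2^\pm(\xi^\lambda z,y)$ on $(\cR/\sC_2)[[\xi-1]]$. By Step 2, it vanishes at torsion points whose second coordinates have unbounded order.

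Monsky's theorem \cite{Mo,Se} says that the torsion zeros of an ideal of $\Zp[[\xi-1,y-1]]$ are the torsion points of a finite union of translates of formal subtori by torsion points. Apply it to the coordinates of $\mathcal F$ in a topological basis of $\mathcal A$ over $\Zp$. We find that $\mathcal F(\xi_0s^c,s^{p^j})=0$ identically in $s$, for some $\xi_0\in\mu_{p^\infty}$, $c\in\Zp$ and $j\ge0$. Hence
\[
\sC_2(z,s^{p^j})\quad\text{and}\quad\sL_2^\pm\big((\xi_0s^c)^\lambda z,s^{p^j}\big)
\]
vanish on a common prime divisor $\mathcal Z$, which survives localisation at $\mathfrak n$.

The only component of $\sC_2=0$ on $s=1$ which survives this localisation is $\{D=0\}$. So $\mathcal Z$ contains $\{D=0,\ s=1\}$, and in particular the points $(f,z_h,1)$. At each of these points the hypersurface $\sC_2(z,s^{p^j})=0$ is smooth, so $\mathcal Z$ is its only component there. Therefore $\mathcal Z$ contains $\{f\}\times\{h=0\}\times\{1\}$ for every $h\in\cH$.

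Put $\epsilon=\xi_0^\lambda$. We have shown that $E(\epsilon z)\sL_1^\pm(\epsilon z)$ vanishes on $D=0$ and on each $\{f\}\times\{h=0\}$. The second factor does not vanish on $D=0$, since $D\nmid\Xi$ modulo $p$. So the first does, and its value at $W=0$, $x=1$ gives $\epsilon(x)=1$. As $|\lambda(x)|=|p|^{n_0}$, it follows that $\epsilon|_{H_1}=1$. By Proposition \ref{prop:join}(i) and (iii), no $h\in\cH$ divides $1-x$ or any $E_v((\epsilon z)^{\pm1})$ with $v\mid N$. So each $h$ divides $\sL_1^{\pr}((\epsilon z)^{\pm1})$, and Proposition \ref{prop:join}(ii) applies.
\end{proof}

\subsection{Removing the ambiguity}

\begin{theorem}\label{thm:patched}
If $F\supset M$, then $\sL^{\pr}\approx\sC^{\pr}$ for every system with $d\ge1$.
\end{theorem}

\begin{proof}
First let $\Theta$ be ample, regular and minimal. By Proposition \ref{prop:rigid}, we have $\sL^{\pr}(z)=u(z)\sC^{\pr}(\epsilon^{-1}z^{\pm1})$, with $u$ a power series with bounded coefficients. Let $\lambda$ be steep, and let $u_\lambda$ be the restriction of $u$. By Lemma \ref{lem:nonzero}, $u_\lambda\ne0$. Moreover $\sL^\circ(\zeta^\lambda)/\sC^\circ(\zeta^\lambda)$ has, at $f$, the same valuation as $u_\lambda(\zeta)$ when $\zeta$ has large order.

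Specialise \eqref{eq:key} at $f$, with $\Psi=\{\zeta^\lambda:\zeta^{p^j}=1\}$, and compare $\mu$-invariants. We obtain
\[
p^j\mu(u_\lambda)+j\deg u_\lambda\le p^j\mu(u)+O(1),
\]
where $\deg$ is the Weierstrass degree. Since $\mu(u_\lambda)\ge\mu(u)$, we have $\mu(u_\lambda)=\mu(u)$ and $\deg u_\lambda=0$. Thus $u\approx1$.

Both $\sL^{\pr}$ and $\sC^{\pr}$ have unramified coefficients, so we may conjugate $\epsilon$ to $\epsilon^2$. It follows that $\sC^{\pr}(\epsilon^{-1}z)\approx\sC^{\pr}(z)$, and hence
\begin{equation}\label{eq:pm}
\sL^{\pr}(z)\approx\sC^{\pr}(z^{\pm1}).
\end{equation}
By \eqref{eq:restr}, this descends from an extension to the original system, with the same sign. So it holds for every system with $d\geq1$, and it is enough to show that each has an extension for which the sign $-$ is impossible.

Take an ample extension, and fix $w\mid p$. Let $\mathcal Y$ be the set of $z$ with $z|_\Gamma=\kk^{2-k}$ and $z(\Theta(\Fr_w))=c_w^{-1}$. By Lemma \ref{lem:zero}, $\sL_f$ vanishes on $\mathcal Y$. By ampleness no $E_v$ does, so $\sL^{\pr}$ vanishes on $\mathcal Y$.

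For $z\in\mathcal Y$, the restriction of $z^{-1}$ to $G_{F_w}$ is $\nu\kappa^{-1}$, which is not in $\{1,\nu,\nu^{-1}\kappa\}$. So $z^{-1}$ is plain for general $z\in\mathcal Y$. Adjoin pairs of places, as in Proposition \ref{prop:join}, until $\Sel_\lambda(z^{-1})=0$, with $\lambda$ zero on the old variables. Then $\sC^{\pr}$ is non-zero on the arc $z^{-1}(1+t)^\lambda$. The new coordinates are split at $w$, so this arc lies in $\mathcal Y^{-1}$. For this system the sign in \eqref{eq:pm} is therefore $+$.
\end{proof}

\section{The abelian main conjecture}

In this section $F$ is a subfield of a Galois $p$-extension of $\QQ$, and all types are elliptic.

\subsection{Descent}

\begin{proposition}\label{prop:descent}
Let $\chi$ have $p$-power order, and suppose that the field $F_\chi$ it cuts out is linearly disjoint from $F^{\cyc}$. Then $\sC_\chi^{\pr}$ divides $\sL_\chi^{\pr}$ after inverting $p$, for every system with $d\ge1$.
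\end{proposition}

\begin{proof}
The field $F'=F_\chi M$ is cyclic over $F$ and linearly disjoint from $F(\mu_{p^\infty})$. Let $\Psi$ be its character group. An element of $\SL_2(\FF_q)$ of order $q+1$ has non-scalar $[F':F]$-th power. So systems over $F$ restrict to systems over $F'$. Theorem \ref{thm:patched}, Shapiro's lemma and the interpolation formula at $f$ now give
\begin{equation}\label{eq:prod}
\prod_{\psi\in\Psi}\sL_\psi^{\pr}\approx\prod_{\psi\in\Psi}\sC_\psi^{\pr}.
\end{equation}

By \eqref{eq:restr} we may replace the system by an ample extension $\Theta_0$ with all $\sC_\psi^{\pr}\ne0$. Apply Proposition \ref{prop:join}, with $\tau$ generating $\Gal(F'/F)$. Choose $x$ to be part of a basis, and such that no $\sC_{\psi,1}^{\pr}$ vanishes on $\{\chi(\tau)x=1\}$.

By \eqref{eq:restr}, some irreducible factor $h'$ of $\sL_{\chi,2}^{\pr}$ vanishes on $\{y=1,\ \chi(\tau)x=1\}$. By \eqref{eq:prod}, it divides some $\sC_{\psi,2}^{\pr}$. Applying \eqref{eq:restr} again gives $\psi(\tau)=\chi(\tau)$, so $\psi=\chi$. Thus $h'$ is the unique factor of $\sC_{\chi,2}^{\pr}$ through each smooth point $z_h$. It therefore vanishes on $\{h=0,\ y=1\}$. So each $h\in\cH$ divides $\sL_{\chi,1}^{\pr}$, and Proposition \ref{prop:join}(ii) applies.
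\end{proof}

\subsection{Getting rid of the tame variables}

\begin{theorem}\label{thm:abelian}
Take a datum with $\chi=1$, with $G$ mapping onto $\Gamma$ with finite kernel, and with all places of $S$ away from $p$ strict. Then $\sL_f\sim\sC_f$ in $\cO'[[G]]$. Moreover
\[
\Pet_F(f)/\eta_F(f)\in\cO'^\times\cdot\Omega_f^{[F:\QQ]}.
\]
\end{theorem}

\begin{proof}
\emph{Step 1: $\sC_f$ divides $\sL_f$.} Write $G=\Gamma\times\Delta$. Let $\Delta_1$ be the Galois group of a cyclic extension of degree $p^j$, totally ramified at one new place $v$ and unramified elsewhere. Let $\mathcal B$ be the quotient of $\cO'[\Delta\times\Delta_1]$ by the norm element of $\Delta_1$.

Start a system with one place whose Frobenius in $\Delta\times\Delta_1$ is a generator $\delta$ of $\Delta_1$, and extend it to a regular system. Form the limits $\sL_f,\sC_f\in\mathcal B[[\Gamma\times H]]$, with strict conditions. Apply Proposition \ref{prop:descent}, \eqref{eq:euler} and Lemma \ref{lem:prim} to each character of $\mathcal B$. They show that $\sC_f$ divides $\sL_f$ after inverting $p$. By regularity, $\sC_f$ is non-zero modulo the maximal ideal of $\mathcal B$, so it is a non-zero-divisor modulo $p$. Hence the divisibility is integral.

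The Euler factors of the system, including the first one $1-\delta$, are non-zero-divisors. Cancelling them, we obtain the divisibility in $\mathcal B[[\Gamma]]$. Now map $\mathcal B$ to $(\cO'/p^j)[\Delta]$ by sending $\delta$ to $1$. The Euler factor at $v$ is a non-zero-divisor modulo $p^j$, as $\Fr_v$ has infinite order in $\Gamma$, so it can be cancelled too. Thus $\sL_f\in(\sC_f,p^j)$ for the original datum. This holds for every $j$, so $\sL_f=u_F\sC_f$ with $u_F\in\cO'[[G]]$.

The element $u_F$ is unique, since $\sL_f$ is a non-zero-divisor. It is a unit if and only if its image in $\cO'[[\Gamma]]$ is a unit. Up to units, that image is independent of $G$, of $S$ and of the conditions at $N$.

\emph{Step 2: $u_\QQ$ is a unit.} Take $G=\Gamma$, minimal $S$ and default conditions. Put $\mathfrak l=-2\alpha'(k)/\alpha(k)$, where the derivative is taken along the Hida family.

Dasgupta \cite{Da} proved Greenberg's trivial zero conjecture for the adjoint. It says that the derivative of Schmidt's function at the trivial zero is $\pm\mathfrak l$ times the interpolation formula with its vanishing Euler factor omitted. In our normalisation, the latter is a unit times
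\[
(k-2)!\,(2\pi i)^{2-k}\,\Lambda^\circ_\QQ(f,1)/\Omega_f .
\]
The functional equation, in which $\gamma_\infty(V)=\pm(k-1)/2\pi^2$, shows that this is a unit times $\eta_f$. So the derivative of $\sL_f(\kk^s)$ at $s=0$ is $\sim\mathfrak l\,\eta_f$.

On the algebraic side, the standard and improved complexes for $T$ differ by $R\Gamma(\FF_p,\cO)$. The improved complex is rationally acyclic, with determinant $\eta_f$. So the derivative of $\sC_f(\kk^s)$ is $\sim\eta_f$ times the Bockstein map $H^0(\FF_p,\cO)[1/p]\to H^1(\FF_p,\cO)[1/p]$. This map sends $1$ to the class of $\log\kappa$ in $H^1(\QQ_p,\sF^1V/\sF^2V)$, modulo the line coming from global classes with the local condition $\sF^1$. That line is spanned by the derivative of $\log\nu_\II$ with respect to the weight, which is $\log\kappa-\mathfrak l\cdot\operatorname{ord}_p$. So this derivative is also $\sim\mathfrak l\,\eta_f$. If $\mathfrak l\ne0$, it follows that $u_\QQ$ is a unit.

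In general, $\alpha$ is not constant in the family. So there is a nearby classical point $f'$ which satisfies Assumption \ref{ass} and has $\mathfrak l\ne0$. Choose $G$, at a large level of a regular system, so that $\sC$ is non-zero in $\FF[[G]]$. In this ring $(u_\QQ-u'_\QQ)\sC=0$, where $u'_\QQ$ is the unit attached to $f'$. So $u_\QQ-u'_\QQ$ is not a unit, and $u_\QQ$ is a unit.

\emph{Step 3: going up.} We can reach $F$ by cyclic steps of degree $p$, passing first to $F\cap\QQ^{\cyc}$. Each step is either totally ramified at $p$, or linearly disjoint from the cyclotomic extension. Changing notation, let $F'/F$ be such a step, and suppose the theorem known for $F$. We claim that $\sL^\circ(\psi)\sim\sC^\circ(\psi)$ at $f$, for each character $\psi\ne1$ of $F'/F$.

In the ramified case no place is improved, and the claim follows by specialisation. In the other case, start a system with a place at which $\psi\ne1$, and extend it to an ample system. By Proposition \ref{prop:descent} we have $\sL_{\psi,f}=u\,\sC_{\psi,f}$, for a power series $u$ with bounded coefficients. By \eqref{eq:restr}, the restriction of $u$ to $\Gamma$ is a unit times the $\psi$-component of $u_F$. So $u(1)$ is a unit.

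Now set $\gamma_0=1$. By \eqref{eq:euler}, both sides are the improved elements multiplied by $\prod_w(1-\psi\Theta(\Fr_w))$, over the $w\mid p$ at which $\psi$ is unramified. This product is non-zero by ampleness. Cancel it, and then remove the tame variables one at a time. We obtain $\sL^\circ(\psi)\sim u(1)\sC^\circ(\psi)$ at $f$, as claimed.

These values are non-zero by Lemma \ref{lem:eta}. So Proposition \ref{prop:bc}, with $G=\Gamma$, gives
\[
\sL_{F',f}\sim\prod_\psi\sL_{\psi,f}\sim\prod_\psi\sC_{\psi,f}\sim\sC_{F',f},
\]
and $u_{F'}$ is a unit. Finally, use strict conditions. The ratio of $\sL_{F',f}$ to the norm of the equivariant element over $F$ is then a unit with coefficients in $\cO'$. By Theorem \ref{thm:measure}, this ratio is $(\Pet_F/\eta_F)^p/(\Pet_{F'}/\eta_{F'})$ evaluated at $f$, up to $\cO'^\times$. This proves the statement about periods.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
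The complex \eqref{eq:SC} is represented by a square matrix $\bM$ over $\cO[[\cG]]$, with cokernel $X$. So $X(\rho)$ is the cokernel of a square matrix over $\cO_\rho[[\Gamma]]$, whose determinant $\det\bM_\rho$ is multiplicative in $\rho$.

An irreducible $\rho$ is induced from a character $\theta$ of an open subgroup, with fixed field $F$. By Shapiro's lemma, $\det\bM_\rho$ is a specialisation of $\sC_f$ over $F$. By Theorems \ref{thm:measure} and \ref{thm:abelian}, and the inductivity of $L$- and $\gamma$-factors, the values $\Lambda(\Ind\theta)$ are interpolated by a constant in $\cO'^\times$ times $\sL_f$. As $\sL_f\sim\sC_f$ is a non-zero-divisor, the theorem follows. We also see that $\bM$ is injective.
\end{proof}

\section{The non-abelian congruences}

\subsection{Class functions on a free product}

Let $\Pi$ be the free pro-$p$ product of finite abelian $p$-groups $A_1,\dots,A_s$ and a finitely generated free pro-$p$ group. We use the following facts from \cite{HR} and \cite[\S9.1]{RZ}.
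\begin{itemize}
\item Every torsion element is conjugate into some $A_i$. The centraliser of a non-trivial element of $A_i$ is $A_i$.
\item An open subgroup $U$ is the free product of a free group and the groups $U\cap xA_ix^{-1}$, with $x$ running over suitable representatives of $U\backslash\Pi/A_i$.
\end{itemize}
For an open subgroup $U$ and a locally constant function $\phi:U^{\ab}\to\Zp$, put
\[
R_j\phi(g)=\sum\phi(x^{-1}g^{p^j}x).
\]
The sum has one term $xU$ for each orbit of $g$ on $\Pi/U$ of length $p^j$. Thus $R_0\phi=\Ind\phi$.

\begin{lemma}\label{lem:induce}
Let $G_1$ be a finite quotient of $\Pi$. Every locally constant class function $\Pi\to\Zp$ which vanishes at $1$ is a finite sum of functions $R_0\phi$, for subgroups $U$ with abelian image in $G_1$.
\end{lemma}

\begin{proof}
Let $I$ be the set of such sums. By Mackey's formula it is closed under products. Let $Z\not\ni1$ be open, closed and stable under conjugation, and let $g\in Z$. We shall find an element of $I$ supported in $Z$ whose value at $g$ is a unit. The limit of its $(p-1)p^n$-th powers is an idempotent in $I$ with the same properties. By compactness, the indicator function of $Z$ then lies in $I$, which proves the lemma.

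Let $R$ be a small open normal subgroup. We choose $U\supset R$ containing $g$, with $U/R$ abelian, and let $\phi$ be the indicator function of a small neighbourhood of $g$ in $U^{\ab}$. Then $R_0\phi$ is supported in $Z$. Its value at $g$ is the size of
\[
Y=\{xU:\ x^{-1}gx\in U,\ \text{with the same class in $U^{\ab}$ as }g\}.
\]

If $g\in A_i$, take $U=A_iR$. The conjugates of $g$ coming from the other double cosets lie in other direct summands of $U^{\ab}$. So $|Y|=1$.

Suppose that $g$ has infinite order. Write $g=g_0^{p^a}$, where $g_0$ is not a $p$-th power. The non-trivial torsion elements form a compact set, and none commutes with $g$. So we can take $R$ so small that none commutes with $g$ modulo $R$, and that $g_0$ is not a $p$-th power modulo $R$. Take $U=\langle g_0\rangle R$. It acts on $Y$ by left multiplication, and the fixed points form a subgroup of $N_\Pi(U)/U$. It suffices to show that this subgroup is trivial.

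If not, it contains a subgroup $U'/U$ of order $p$. All elements of $U'$ commute with $g$ modulo $R$. So $U'$ is torsion-free, and hence free. Then $U^{\ab}$ is torsion-free, so $U'$ fixes the class of $g_0$, and $U'/R$ is abelian. A Schreier basis shows that $U^{\ab}$ is the sum of a free $\Zp[U'/U]$-module and a line spanned by the $p$-th power of an element of $U'$. Hence invariant classes become $p$-th powers in $U'^{\ab}$. So $g_0$ is a $p$-th power modulo $R$, which is a contradiction.
\end{proof}

\subsection{Coherent functions}

Let $G$ be a finite $p$-group. Call a homomorphism $u$ from the group of virtual representations of $G$ to $\overline{\ZZ}_p^\times$ \emph{coherent} if, for each subgroup $U$, there is $u_U\in\cO'[U^{\ab}]^\times$ with $u(\Ind\theta)=\theta(u_U)$ for all characters $\theta$ of $U^{\ab}$. An example is the function $\Det v:\rho\mapsto\det\rho(v)$, for $v\in\cO'[G]^\times$.

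\begin{proposition}\label{prop:coherent}
Let $\Pi\to G$ be a surjection which kills each $A_i[p]$. There is a finite quotient $\widetilde G$ of $\Pi$ over $G$, independent of $\cO'$, such that every coherent function on $\widetilde G$ restricts on $G$ to an element of $\Det(\cO'[G]^\times)$.
\end{proposition}

\begin{proof}
Let $U\subset\Pi$ be the preimage of a subgroup $\overline U\subset G$. By the structure of open subgroups, the $p$-torsion of $U^{\ab}$ dies in $\overline U^{\ab}$. By compactness, there is a finite quotient $G_1$ of $\Pi$ over $G$ in which the same holds for the preimage of every $\overline U$.

Let $u$ be coherent on a finite quotient of $\Pi$. Define $\log u$, a combination of conjugacy classes with coefficients in $\cO'[1/p]$, by $\tr\rho(\log u)=\log u(\rho)$. Let $\varphi$ be the Frobenius of $\cO'$. Put $\Phi(a[g])=\varphi(a)[g^p]$ and $\bL(u)=(1-p^{-1}\Phi)\log u$.

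We use the theorem of Oliver and Taylor \cite[Ch.~6]{Ol}. It says that $\bL(\Det v)$ has integral coefficients. It also says that the image of $\bL\circ\Det$ is the kernel of a homomorphism on integral combinations which factors through the abelianisation of the group.

For a function $h$, write $h^{(p)}(g)=h(g^p)$. Counting orbits gives
\[
(R_0\phi)^{(p)}=R_0(\phi^{(p)})+pR_1\phi,\qquad (R_j\phi)^{(p)}=pR_{j+1}\phi\quad(j\ge1).
\]
So the following sum telescopes:
\begin{equation}\label{eq:tele}
\sum_{j\ge0}\varphi^j\langle\bL(u),R_j\phi\rangle=\langle\bL(u_U),\phi\rangle\in\cO'.
\end{equation}

Call a locally constant class function $h:\Pi\to\Zp$ \emph{integral} if $\langle\bL(u),h\rangle\in\cO'$ for all coherent $u$ on all sufficiently large finite quotients. Let $m\ge1$. We claim that $h$ is integral if it is supported on elements whose image in $G_1$ has order at least $p^m$. This is vacuous for large $m$, and we use descending induction.

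Write $h=\sum R_0\phi$ as in Lemma \ref{lem:induce}. Since each $U$ has abelian image in $G_1$, we may cut down each $\phi$ so that it satisfies the same support condition. For $j\ge1$, the function $R_j\phi$ is then supported on elements of order at least $p^{m+1}$ in $G_1$, so it is integral. By \eqref{eq:tele}, so is $R_0\phi$. This proves the claim. The constant function is integral too, by \eqref{eq:tele} with $U=\Pi$.

We can therefore choose $\widetilde G$ so that, for every coherent $u$ on it, $\bL(u)$ has integral coefficients on $G_1$. On $G_1^{\ab}$ the function $u$ comes from a unit. So there is $v\in\cO'[G_1]^\times$ with $\bL(u)=\bL(\Det v)$ on $G_1$.

The operator $1-p^{-1}\Phi$ is injective, so $t=u/\Det v$ takes values in roots of unity. Each $t_U$ is thus a torsion unit, and so is a root of unity of $\cO'$ times an element of $U^{\ab}$ \cite[Ch.~7]{Ol}. Adjust $v$ so that $t_{G_1}=1$. We show by induction on the index that $t_U\in U^{\ab}[p]$. Let $U\subset U'$ have index $p$. The image of $t_U$ in $\cO'[U'^{\ab}]$ is the norm of $t_{U'}$, which is $t_{U'}^p=1$. So $t_U\in U^{\ab}$. As $t_U$ is invariant under $U'$, the transfer of this image is $t_U^p$, which is therefore $1$.

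By the choice of $G_1$, it follows that $t=1$ on the monomial representations of $G$, and hence on all its representations.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Let $\bM$ be as in the proof of Theorem \ref{thm:A}. Let $u(\rho)$ be the value at $\kk^{2-k}$ of the unit $L_p(\rho)/\det\bM_\rho$. By Theorem \ref{thm:abelian}, $u$ is coherent on every finite quotient of $\cG$. This holds for any Galois $p$-extension $K$. The subgroup $\Gal(K\QQ^{\cyc}/K)$ is central, so each irreducible $\rho$ is induced from a character of one of the finitely many subgroups containing it. Hence $u$ is Galois-equivariant over a single ring $\cO'$.

Let $G$ be a finite quotient of $\cG$, and let $\ell\ne p$ ramify in $K$. Since $e_\ell\mid\ell-1$, the map $G_{\QQ_\ell}\to G$ factors through $A_\ell=\QQ_\ell^\times/\QQ_\ell^{\times p^n}$ for large $n$. Since $pe_\ell\mid\ell-1$, it kills $A_\ell[p]$, after increasing $n$. Let $\Pi$ be the free product of the $A_\ell$ and a free group mapping onto $G$. Let $\widetilde G$ be as in Proposition \ref{prop:coherent}.

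The embedding problem $\widetilde G\to G$ is solvable at every place. At the ramified primes $\ell\ne p$ this holds by construction. At $p$ it holds because the maximal pro-$p$ quotient of $G_{\QQ_p}$ is free, and at the other places it is clear. The field cut out by $G$ does not contain $\mu_p$. In this situation Neukirch's theorem \cite[Theorem 9.5.5]{NSW} says that a locally solvable embedding problem with $p$-group kernel has a proper solution. We obtain a field $\widetilde K$ with Galois group $\widetilde G$.

Let $\widetilde u$ be the function attached to $K\widetilde K$ and a suitable set $\widetilde\Sigma\supset\Sigma$. It is coherent on $\widetilde G$, so on $G$ it lies in $\Det(\cO''[G]^\times)$, for some finite unramified $\cO''$.

Over $\cG$, enlarging $\Sigma$ to $\widetilde\Sigma$ extends $X$ by the cokernels of the matrices $1-\Fr_\ell$ on $\cT$. It multiplies $\Lambda$ by their determinants. Two square presentations of the same module over a local ring are stably equivalent. Hence $\widetilde u/u\in\Det(\cO[G]^\times)$ on $G$, and so $u\in\Det(\cO''[G]^\times)$ on $G$. By Taylor's fixed point theorem \cite[Ch.~8]{Ta}, the elements of this group which are Galois-equivariant over $\cO'$ form $\Det(\cO'[G]^\times)$.

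This holds for every $G$. By compactness there is $v\in\cO'[[\cG]]^\times$ with $u=\Det v$. Let $v'$ be its image under the automorphism $g\mapsto\kk^{k-2}(g)g$. Multiplying one column of $\bM$ by $v'$ gives the matrix required in Theorem \ref{thm:B}. \qed

\end{document}
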